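\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[SQG patches attached to a boundary]{Local existence and finite time singularities for SQG patches attached to a boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study temperature patches that lie on the boundary of the half-plane for the surface quasi-geostrophic equation itself, the case $\alpha=1$ of the generalized SQG family. Published results on well-posedness and blow-up with nonzero boundary temperature require $\alpha\le 1/2$. First, we prove local well-posedness for SQG patches whose fronts meet the boundary tangentially, in thin cusps. The tips of these cusps are not carried by the flow. They move through the fluid at speed $4\log 2$ times the temperature, however thin they are. Second, we prove stable singularity formation: for an open set of data, with no symmetry, two patches collide in finite time. For odd data a singularity is unavoidable even if only $C^1$ regularity of the tip is required. Finally, every solution consisting of a single patch leaves the well-posedness class in finite time, with an explicit bound on its lifespan.
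\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the surface quasi-geostrophic equation (SQG) on $\R^2_+=\R\times(0,\infty)$,
\begin{equation}\label{sqg}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=(\p_y\psi,-\p_x\psi),
\end{equation}
where
\begin{equation}\label{psi}
\begin{gathered}
\psi(x,y)=\int_{\R^2_+}G(x-x',y,y')\,\theta(x',y')\,dx'dy',\\
G(z,a,b)=\frac{1}{\sqrt{z^2+(a-b)^2}}-\frac{1}{\sqrt{z^2+(a+b)^2}} .
\end{gathered}
\end{equation}
Up to a constant, which can be absorbed in $\theta$, the function $\psi$ is $(-\Delta)^{-1/2}$ applied to the odd extension of $\theta$. It vanishes on the wall $y=0$, so $u$ is tangent there. Replacing the square roots by the power $\alpha/2$ gives the generalized SQG equations. They join 2D Euler ($\alpha=0$) to SQG ($\alpha=1$), the geophysical model proposed in \cite{CMT} as an analogue of 3D Euler.

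Patches are solutions for which $\theta$ is piecewise constant. In the plane, regular SQG patches exist locally in time \cite{R,G,CS}, and the simulations in \cite{CFMR,SD} indicate that they become singular. Collisions of smooth fronts are excluded, under various hypotheses, in \cite{GS,KL,JZ1}. An unbounded front that forms a corner was recently constructed for $7/4<\alpha<2$ in \cite{GSP}.

The first singularities were found in the half-plane, for patches lying on the wall along a segment. Local existence and blow-up were proved for $0<\alpha<1/12$ in \cite{KYZ,KRYZ}, and for $0<\alpha<1/3$ by Gancedo and Patel \cite{GP}. See \cite{MTXX} for more general kernels and \cite{JZ2} for touching patches in the plane. For solutions that are locally Lipschitz in the interior, Zlato\v{s} \cite{Z} reached $\alpha\le1/2$, and the corresponding problem is ill-posed for $\alpha>1/2$ \cite{Z,JKY}. All these arguments need $\theta\ne0$ on the wall. For SQG this makes the velocity infinite there, and Jeong, Kim and Miura \cite{JKM} showed that smooth data of this kind have in general no $C^1$ solution. They point out that even finding a well-posedness class with nonzero boundary values is a serious difficulty when $\alpha>1/2$.

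In this paper we find such a class for SQG and prove that singularities form in it. The class cannot consist of regular patches, which are unable to keep a contact segment (Proposition \ref{nocontact}). Instead we take
\begin{equation}\label{patch}
\theta=\sum_{i=1}^n\theta_i\one_{\{0<y<w_i(x,t)\}},\qquad \theta_i\in\R\setminus\{0\},
\end{equation}
where $w_i$ is positive on an interval $(l_i,r_i)$ and zero elsewhere. Each front $y=w_i$ is a regular graph that merges with the wall at the two \emph{tips} $l_i$ and $r_i$.

To be precise, fix an integer $p\ge20$ and an amplitude $0<\lambda\le1$, and write
\begin{equation}\label{profile}
w_i(l_i+L_i\xi)=\lambda L_i\,\phi(\xi)^pf_i(\xi),\qquad L_i=r_i-l_i,\quad \phi=\xi(1-\xi),\quad 0<\xi<1 .
\end{equation}
Let $s=\log(\xi/(1-\xi))$, so that $\p_s=\phi\,\p_\xi$. With $N=20$, set
$$
\|g\|^2=\int_\R \frac{g^2}{\phi}\,ds,\qquad
\|f\|_X=\|f\|_{L^\infty}+\|\p_sf\|+\|\p_s^4f\|+\|\mu^{N-4}\p_s^Nf\|,
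$$
where $\mu=\xi^{p-2}$ for a patch with $\theta_i>0$ and $\mu=(1-\xi)^{p-2}$ for one with $\theta_i<0$. We call \eqref{patch} \emph{admissible of size $R$} if
$$
\|f_i\|_X\le R,\qquad f_i\ge R^{-1},\qquad R^{-1}\le L_i\le R,\qquad r_i<l_{i+1}.
$$
Any positive $f_i\in C^{20}([0,1])$ is allowed, and every admissible $w_i$ belongs to $C^3(\R)$.

A \emph{weak solution} is a bounded $\theta$, weakly continuous in time and supported in a fixed bounded set, with $\frac d{dt}\int\theta\varphi=\int\theta u\cdot\nabla\varphi$ for all $\varphi\in C_c^\infty(\R^2)$. It is an \emph{admissible solution} if, on compact time intervals, it is admissible of bounded size and $l_i$, $r_i$, $f_i$ are uniformly Lipschitz in $t$. We put
\begin{equation}\label{U}
c_*=4\log2,\qquad U(x)=2\sum_{k}\theta_k\int_\R\Big(\frac1{|x-x'|}-\frac1{\sqrt{(x-x')^2+w_k(x')^2}}\Big)dx' .
\end{equation}
The function $U$ is the fluid velocity on the part of the wall not covered by the patches.

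\begin{thm}[\textbf{Local existence}]\label{LE}
For every $R$ there are $T_0>0$ and $R'$, depending only on $R$, $p$ and $\theta_1,\dots,\theta_n$, with the following property. Every admissible datum of size $R$ generates a unique admissible solution of \eqref{sqg}--\eqref{psi} on an interval $[0,T)$, $0<T\le T_0/\lambda$, and this solution has size $R'$. Either $T=T_0/\lambda$, or $l_{i+1}(t)-r_i(t)\to0$ as $t\to T$ for some $i$. The tips satisfy
\begin{equation}\label{tips}
\dot l_i=c_*\theta_i+U(l_i),\qquad \dot r_i=c_*\theta_i+U(r_i).
\end{equation}
\end{thm}

The term $c_*\theta_i$ is special to SQG. A flat layer of thickness $w$ and unit temperature carries a flux proportional to $w^{2-\alpha}$. Its mean speed therefore tends to zero with $w$ if $\alpha<1$, and to infinity if $\alpha>1$. For $\alpha=1$ the logarithmic divergences produced by the front and by the wall cancel, and the mean speed is exactly $c_*$. Since Theorem \ref{LE} is uniform in the distance between the patches, this gives a stable singularity.

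\begin{thm}[\textbf{Stable collision}]\label{collision}
Let $n=2$, $\theta_1>\theta_2$ and $c=c_*(\theta_1-\theta_2)$. For every $R$ there is $\delta>0$ with the following property. If an admissible datum of size $R$ has gap $g_0=l_2-r_1$ with $\lambda g_0<\delta$, then the two patches collide at a time
$$
T=\frac{g_0}{c}\big(1+O(\lambda^2g_0)\big).
$$
The solution has size $R'$ up to time $T$, and $\dot r_1-\dot l_2\to c$ as $t\to T$.
\end{thm}

The hypothesis holds on an open set of data $(l_i,r_i,f_i)$. It covers any two patches that are close enough, and any two patches at any distance once they are made thin enough. The temperatures may have the same sign.

In the odd setting of \cite{KRYZ} no smallness is needed, and the singularity cannot be avoided by passing to a weaker class. Let $r:[0,T]\to\R$ be continuous, with $T>0$. An \emph{edge profile at $r$} is a continuous function $w$ on $\{|x-r(t)|\le\delta,\ 0\le t\le T\}$, for some $\delta>0$, such that $0\le w<\delta$ and $w>0$ exactly when $x<r(t)$. We write $Q(t)=(r(t)-\delta,r(t)+\delta)\times(0,\delta)$.

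\begin{thm}[\textbf{Odd solutions}]\label{odd}
Let $\theta$ be a weak solution on $[0,T]$, $T>0$, which is odd in $x$ and nonnegative for $x<0$.
\begin{enumerate}
\item[(a)] Suppose that $\theta=\one_{\{y<w\}}$ in $Q(t)$, where $w$ is an edge profile at $r<0$ and $\p_xw$ is continuous. Then $r(t)\ge r(0)+c_*t$. In particular $T<|r(0)|/c_*$.
\item[(b)] Suppose that $\theta=\one_{\{y<w\}}$ for $x<0$, where $w\ge0$ is continuous, $w(0,t)=0$, and $w(\cdot,0)>0$ on some interval $(-\eta,0)$. Then $\sup_{t\le T}\|\p_xw\|_{L^\infty}=\infty$.
\end{enumerate}
\end{thm}

Thus for every odd admissible pair with $\theta_1=1$, by time $|r_1(0)|/c_*$ either the tips meet or they stop being $C^1$ cusps. This holds whatever the rest of the front does, and in particular if it overturns. By (b), an odd solution cannot be continued by Lipschitz graphs after the tips have met.

One patch alone also breaks down, however thin it is.

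\begin{thm}[\textbf{Breakdown of a single patch}]\label{single}
Let $n=1$ and $\theta_1=1$. For an admissible datum put $M=\int w\,dx$, $I=\int w^2dx$ and $\ell=M^{-1}\int(x-l)\,w\,dx$. The maximal time of existence satisfies
$$
T_*\le \frac{8\ell^2(8\ell^3+I)}{M^2},
$$
and $\limsup_{t\to T_*}(\|f\|_X+\|1/f\|_{L^\infty})=\infty$.
\end{thm}

Our last statement explains why we work with cusps. Its hypothesis describes the left end of the contact segment of a regular patch, as in \cite{KRYZ,GP}.

\begin{prop}\label{nocontact}
No weak solution of \eqref{sqg}--\eqref{psi} satisfies $\theta=\one_{\{y>w\}}$ in $Q(t)$ for an edge profile $w$ that is uniformly Lipschitz in $x$.
\end{prop}

Two limitations should be stated. The singularity in Theorem \ref{collision} is a collision of tips, with bounded curvature up to that time, and it says nothing about regular patches in the whole plane. In Theorem \ref{single} we do not identify the breakdown, which may be an overturning of the front.

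The main difficulty is Theorem \ref{LE}. The equation for a front near a rigid wall was derived, for fronts that do not touch it, in \cite{HSZ}. For a thin layer it formally reduces to
$$
w_t+c_*w_x+\p_x\big(\log(1/w)\,w\,(w^2)_{xx}\big)\approx0 .
$$
Apart from the drift and the logarithm, this is the degenerate KdV equation solved by Germain, Harrop-Griffiths and Marzuola \cite{GHM}. Waves run towards the rear tip while their frequency grows like $w^{-2/3}$, a known source of ill-posedness \cite{JO}. From \cite{GHM} we borrow the use of weights that degenerate at the tip and of a fourth order regularization. The gain from a monotone weight goes back to Kato \cite{K}. The full equation is nonlocal, and its dispersion changes from third order to logarithmic at wavelength $w$. We treat all wavelengths at once by reducing the energy estimate to a pointwise inequality for the kernel (Lemma \ref{main}). The virial argument behind Theorem \ref{single} is modelled on that of Zilburg and Rosenau \cite{ZR} for compacton equations, with an exact concavity inequality in place of their identity. The positivity of the odd kernel in Theorem \ref{odd} is used as in \cite{KRYZ}.

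Section \ref{s2} derives the contour equation in coordinates that fix the tips. Section \ref{s3} proves Theorem \ref{LE}. Section \ref{s4} contains the proofs of Theorems \ref{collision} and \ref{odd} and of Proposition \ref{nocontact}, and Section \ref{s5} that of Theorem \ref{single}.

\section{Contour Equation with Fixed Tips}\label{s2}

For a weak solution, $\psi$ is continuous in $(x,y,t)$ and $\nabla\psi\in L^2$. If $D$ is the region under a compactly supported Lipschitz graph $w$, the divergence theorem gives
$$
\int_Du\cdot\nabla\varphi=\int_\R\psi(x,w(x))\,\frac{d}{dx}\varphi(x,w(x))\,dx .
$$
Hence \eqref{patch} is a weak solution if and only if each $w=w_i$ satisfies
\begin{equation}\label{contour}
\p_tw+\p_x\Psi=0,\qquad \Psi(x,t)=\psi(x,w(x,t),t).
\end{equation}
Equation \eqref{contour} also holds, in the sense of distributions, wherever $\theta$ or $1-\theta$ coincides near the wall with the indicator of the region under a continuous graph. To see this, use test functions that do not depend on $y$ below the graph.

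Let $F(z,a,b)=\int_0^bG(z,a,y)\,dy$ and $E=F/a$. Since $\int_\R G(z,a,y)\,dz=2\log\frac{a+y}{|a-y|}$, we have
\begin{equation}\label{cstar}
\int_\R F(z,a,a)\,dz=c_*a .
\end{equation}

Fix one patch and drop its index. In this section and the next, $\theta$ denotes its temperature. We use $\xi=(x-l)/L$ as a coordinate on the whole line, and set $h=w/L=\lambda\phi^pf$ and $h_k=w_k/L$ for the other patches. Primes denote evaluation at $\xi'$. We write
$$
z=\xi-\xi',\qquad \sigma=s-s',\qquad \tau=\phi_s/\phi=1-2\xi,\qquad \e=\lambda\phi^{p-1}.
$$
For $\xi,\xi'\in(0,1)$ one has
\begin{equation}\label{z}
z=2\sinh(\sigma/2)\sqrt{\phi\phi'},\qquad e^{-|\sigma|}\le\phi'/\phi\le e^{|\sigma|}.
\end{equation}
Let $0\le\chi(\sigma)\le1$ be smooth and even, equal to $1$ for $|\sigma|\le1/2$ and supported in $|\sigma|<1$. We set $\chi=0$ when $\xi'\notin(0,1)$. By \eqref{cstar},
$$
\Psi/L=h\,\big(c_*\theta+V(\xi,f)\big)+\theta\lambda\phi^p\mathcal N[f].
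$$
The near term is given by
\begin{equation}\label{near}
\lambda\phi^p\mathcal N[f]=\int_\R\chi\,\phi'\int_h^{h'}G(z,h,y)\,dy\,d\sigma ,
\end{equation}
and the far term by
\begin{equation}\label{far}
V(\xi,f)=\theta\int_\R(1-\chi)\big[E(z,a,h')-E(z,a,a)\big]d\xi'+\sum_{k\ne i}\theta_k\int_\R E(z,a,h_k')\,d\xi' .
\end{equation}
In \eqref{far}, $a=\lambda\phi(\xi)^pf$, and this $f$ is regarded as an independent real variable.

With $\beta=\dot l+\dot L\xi$, equation \eqref{contour} reads $Lh_t+2\dot Lh+\p_\xi(\Psi/L-\beta h)=0$. Dividing by $\lambda\phi^p$, we arrive at
\begin{equation}\label{eqf}
f_t=\mathcal F,\qquad L\mathcal F=-2\dot Lf-\big(\p_s+(p+1)\tau\big)(Wf)-\frac\theta\phi\,(\p_s+p\tau)\,\mathcal N[f],
\end{equation}
where $W(s,f)=(c_*\theta+V-\beta)/\phi$. We will solve the system formed by \eqref{tips} and the equations \eqref{eqf} for all the patches.

\section{Proof of Theorem \ref{LE}}\label{s3}

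Constants may depend on $p$, the temperatures and the size of the configuration. They never depend on $\lambda$ or on the gaps $l_{i+1}-r_i$. By the symmetry $(x,\theta)\mapsto(-x,-\theta)$, it is enough to estimate a patch with $\theta>0$.

\subsection{Weighted inequalities}
The functions $\phi$, $\mu$ and $\e$ are comparable to constants on each interval $I_m=[m,m+1]$, $m\in\mathbb Z$, of the $s$-axis. Put $\mu_j=\mu^{\max(j-4,0)}$. Apply on each $I_m$ the inequality
$$
\delta^k\|\p^kg\|_{L^2}\le C(\|g\|_{L^2}+\delta^{K}\|\p^Kg\|_{L^2}),\qquad 0\le k\le K,\quad 0<\delta\le1,
$$
and then Sobolev embedding. This gives
\begin{equation}\label{interp}
\|\mu_j\p_s^jf\|\le C\quad(1\le j\le N),\qquad |\p_s^jf|\le C\phi^{1/2}\mu_{j+1}^{-1}\quad(1\le j<N).
\end{equation}
For $j\le3$ the pointwise bound is $C\phi^{1/2}$, and it uses only $\|\p_sf\|$ and $\|\p_s^4f\|$.

\begin{lemma}\label{prod}
Let $j\in\{4,N\}$. Let $\Pi$ be a nonempty product of at most $N+2$ factors $\p_s^{j_k}f(s-\sigma_k)$, where $|\sigma_k|\le1$, $1\le j_k\le j$ and $\sum(j_k-1)\le j+1$. Then $\|\mu_j\phi^{-1/2}\Pi\|_{L^2(I_m)}\le c_m$, where the $c_m$ do not depend on the $\sigma_k$ and $\sum c_m^2\le C$.
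\end{lemma}

\begin{proof}
Estimate a factor of highest order $j_1$ in $L^2$ and the others in $L^\infty$. By \eqref{interp} this costs $\mu^{-1}$ to the power $(j_1-4)_++\sum_{k\ge2}(j_k-3)_+$. If $j_k\le3$ for all $k\ge2$, this power is at most $j-4$. Otherwise $j_1\ge4$, and the power is at most $\sum(j_k-1)-3-2\le j-4$.
\end{proof}

\subsection{Controlling the far terms}

\begin{lemma}\label{lemfar}
We have $V(0,f)=U(l)$ and $V(1,f)=U(r)$. If $\dot l$ and $\dot r$ are given by \eqref{tips}, then for $R^{-1}\le f\le R$,
\begin{equation}\label{Wbound}
|\dot L|+|W|\le C\lambda,\qquad |\p_s^j\p_f^kW|\le C\lambda\phi\quad(1\le j+k\le N+2).
\end{equation}
For two configurations, $\dot l-\dot{\tilde l}$, $\dot r-\dot{\tilde r}$ and $\p_s^j\p_f^k(W-\tilde W)$ with $j+k\le1$ are bounded by
\begin{equation}\label{Wdiff}
C\sum_{m=1}^n\Big(|l_m-\tilde l_m|+|r_m-\tilde r_m|+\int_0^1\phi^{2p-4}|f_m-\tilde f_m|\,d\xi\Big).
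\end{equation}
Moreover $W-\tilde W$ satisfies \eqref{Wbound} with $\lambda$ replaced by the distance between the configurations, where the $f_m$ are measured in $L^\infty$.
\end{lemma}

\begin{proof}
With $\Gamma(z,t)=(z^2+t^2)^{-1/2}$ we have
$$
E(z,a,b)=-\int_0^1\!\int_0^b\!\int_{-y}^y\p_t^2\Gamma(z,\vartheta a+t)\,dt\,dy\,d\vartheta .
$$
Hence, for $0\le b\le C|z|$,
\begin{equation}\label{Ebound}
|\p_z^j\p_a^k(b\p_b)^mE|\le Cb^2|z|^{-3-j-k}.
\end{equation}
By \eqref{z}, on the support of $1-\chi$ we have $|z|\ge c\phi$, and also $|z|\ge c\phi'$ when $\xi'\in(0,1)$. A point in the base of another patch is at distance at most $|z|$ from a tip of that patch. Therefore $h'$ and $h_k'$ are bounded by $C\lambda\min(1,|z|)^p$ throughout \eqref{far}.

Differentiate \eqref{far} in $\xi$ at fixed $\xi'$. Derivatives of $\chi$ are supported where $|z|\approx\phi$, and each of them costs a factor $C/\phi$. In the terms containing $h'$ or $h_k'$, derivatives of order at most $N+3$ in $(\xi,a)$ give integrands bounded by $C\lambda^2(1+|z|)^{-3}$, because $2p-3\ge N+4$. The term containing $E(z,a,a)$ is $O(\lambda^2\phi^{2p-2})$, and so are all its derivatives in $s$ and $f$.

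It follows that $V(\cdot,f)$ has norm $O(\lambda^2)$ in $C^{N+3}([0,1])$. Its endpoint values are $U(l)$ and $U(r)$, since $E(z,0,b)=2|z|^{-1}-2(z^2+b^2)^{-1/2}$. By \eqref{tips} the numerator of $W$ vanishes at both endpoints, so $W(\cdot,f)$ is $O(\lambda^2)$ in $C^{N+2}([0,1])$. Since $\p_s=\phi\p_\xi$, this proves \eqref{Wbound} for $k=0$. For $k\ge1$ we use that $\p_fa=\lambda\phi^p$.

For the differences, join the two configurations by a segment and write each integral in the variable of the patch that produces it. A variation of $f_m$ multiplies the bound \eqref{Ebound} by $C|f_m-\tilde f_m|$. After at most one derivative, the integrand is then $O(\phi^{2p-4}|f_m-\tilde f_m|)$. A variation of the tips costs at most a factor $1+|z|^{-1}$, for which there is room above. Finally, if $n_0(\xi)$ vanishes at $0$ and $1$, then $n_0/\phi$ and $\p_s(n_0/\phi)$ are bounded by $C\|n_0\|_{C^1}$. This gives \eqref{Wdiff}. The last assertion follows from the same computation with more derivatives.
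\end{proof}

\subsection{Controlling the near terms}
From now on, $\p_s$ acts on functions of $(s,\sigma)$ at fixed $\sigma$. Let $Df=(f-f')/\sigma$, which is an average of translates of $f_s$. Define
$$
e_p=(\phi'/\phi)^p,\qquad \zeta=\frac z{\phi\sigma},\qquad q=Df+\frac{1-e_p}{\sigma}f',\qquad f_\vartheta=(1-\vartheta)f+\vartheta e_pf' .
$$
By \eqref{z}, the functions $\log e_p$, $\log\zeta$ and $(1-e_p)/\sigma$ are bounded with all their derivatives for $|\sigma|\le1$. Also $h-h'=\lambda\phi^p\sigma q$. Writing the difference in $G$ as a single fraction, we find
$$
\mathcal N[f]=\int m(s,\sigma,f,Df)\,d\sigma,\qquad
m=-\chi\,\frac{\phi'}{\phi}\,\sigma q\int_0^1\frac{4\e^2ff_\vartheta\,d\vartheta}{R_-R_+(R_-+R_+)},
$$
$$
R_-=|\sigma|\sqrt{\zeta^2+\vartheta^2\e^2q^2},\qquad R_+=\sqrt{\sigma^2\zeta^2+\e^2(f+f_\vartheta)^2}.
$$
Here $m$ is a function of $(s,\sigma,f,d)$, with $d=Df$ and $f'=f-\sigma d$. We have $R_-\approx|\sigma|$ and $R_+^2\approx\sigma^2+\e^2$, and differentiation in $(s,f,d)$ does not increase these sizes. So every derivative of $m$ in $(s,f,d)$ is $O(|\sigma|k_\e)$, where
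\begin{equation}\label{k}
k_\e=\frac{\e^2\,\one_{\{|\sigma|<1\}}}{|\sigma|(\sigma^2+\e^2)},\qquad \frac1\phi\int|\sigma|k_\e\,d\sigma\le\pi\lambda\phi^{p-2}.
\end{equation}
Differentiating \eqref{near} with respect to $f'$ gives
$$
\p_dm=-\sigma J,\qquad J(s,\sigma)=\chi\,\phi'e_p\,G(z,h,h').
$$
Note that $\phi^{2p+1}J$ is symmetric in $(s,s')$. For a function $v$ we write $\Delta=v-v'$ and
$$
\mathcal L_jv=\big(\p_s+(p-j)\tau\big)\int J\Delta\,d\sigma+j\int (\p_sJ)\,\Delta\,d\sigma .
$$

\begin{lemma}\label{lemnear}
Let $j\in\{4,N\}$ and $v=\p_s^jf$. Then
\begin{equation}\label{eqv}
L\,\p_s^j\mathcal F=\frac\theta\phi\,\mathcal L_jv-A\,v_s+\mathcal R_j,\qquad |A|+|A_s|+\|\mu_j\mathcal R_j\|\le C\lambda .
\end{equation}
Moreover
\begin{equation}\label{Y}
\|\mathcal F\|_Y:=\|\mathcal F\|_{L^\infty}+\|\p_s\mathcal F\|+\|\p_s^2\mathcal F\|+\|\mu_N\p_s^{N-2}\mathcal F\|\le C\lambda,
\end{equation}
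and $\mathcal F$ is a locally Lipschitz function of $(l_k,r_k,f_k)_k\in(\R^2\times X)^n$ with values in $Y$.
\end{lemma}

\begin{proof}
By the Leibniz rule, $\p_s^j[\phi^{-1}(\p_s+p\tau)\mathcal N]$ equals $\phi^{-1}[\p_s^{j+1}\mathcal N+(p-j)\tau\p_s^j\mathcal N]$ plus bounded multiples of $\phi^{-1}\p_s^k\mathcal N$ with $k<j$.

By the chain rule, the integrand of $\p_s^k\mathcal N$ is a sum of derivatives of $m$ multiplied by products of factors $\p_s^{a}f$ and $D\p_s^{a}f$, where $a\ge1$ and $\sum a\le k$. Count $D$ as one more derivative. Every term in which all factors have order at most $j$ goes into $\mathcal R_j$. Indeed, it is controlled by Lemma \ref{prod}, \eqref{k} and Minkowski's inequality on each $I_m$, and terms with no factor are $O(\lambda\phi^{p-2})$. The remaining terms are
$$
\p_dm\;Dv_s+(j+1)\Big(\frac{d}{ds}\p_dm\Big)Dv+\p_fm\;v_s
$$
in $\p_s^{j+1}\mathcal N$, and $\p_dm\,Dv$ in $\p_s^j\mathcal N$. Since $\p_dm\,Dv=-J\Delta$, they produce $\mathcal L_jv$ and a transport term.

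In the other terms of \eqref{eqf}, $v_s$ appears only with the coefficient $\p_f(Wf)$. By \eqref{Wbound} and $\tau_s=-2\phi$, what is left is a sum of terms that are $O(\lambda\phi)$ or are $O(\lambda)$ times a product as in Lemma \ref{prod}. This proves \eqref{eqv}, with $A=\p_f(Wf)+\theta\phi^{-1}\int\p_fm\,d\sigma$.

The function $\mathcal F$ contains at most two derivatives of $f$. So the expansions of the quantities in \eqref{Y} contain only terms of the kind just estimated. A variation $g$ of $f$ either replaces one factor by the same derivative of $g$, or adds a bounded factor $g$ or $Dg$. Together with the last assertion of Lemma \ref{lemfar}, this gives the Lipschitz property.
\end{proof}

\subsection{The main cancellation}
The operator $\phi^{-1}\mathcal L_j$ loses derivatives, and we need to find a sign. Put $\omega=(\zeta^2+\e^2q^2)^{1/2}$. Then
$$
J=\chi\Lambda\kappa,\qquad \kappa=\frac1{|\sigma|}-\frac1{\sqrt{\sigma^2+\Theta^2}},\qquad
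\Lambda=\frac{(\phi'/\phi)^{p+1}}{\omega},\qquad \Theta=\frac{2\e\sqrt{e_pff'}}{\omega}.
$$
Regard $\kappa$ as a function of $(\sigma,\Theta)$, and let $\kappa_1=\Theta\p_\Theta\kappa=\Theta^2(\sigma^2+\Theta^2)^{-3/2}$. We have $\kappa\approx k_\e$ for $|\sigma|<1$, and
\begin{equation}\label{kappa}
\sigma\p_\sigma\kappa=-(\kappa+\kappa_1),\qquad 0\le\kappa_1\le2\kappa .
\end{equation}
The identity expresses homogeneity. The inequality follows from $\kappa=\Theta^2/(|\sigma|\varrho(|\sigma|+\varrho))$, where $\varrho=\sqrt{\sigma^2+\Theta^2}\ge|\sigma|$.

By \eqref{interp}, $\log\Lambda$ and $\log(\Theta/\e)$ are bounded in $C^2$ as functions of $(s,\sigma)$. At $\sigma=0$ we have $\omega^2=1+\e^2(f_s+p\tau f)^2$. Hence, at $\sigma=0$,
$$
\p_s\log\Lambda=O(\phi^{1/2}),\qquad \p_s\log\Theta=(p-1)\tau+O(\phi^{1/2}).
$$
It follows that
\begin{equation}\label{Jder}
\begin{aligned}
\sigma\p_\sigma J&=-\chi\Lambda(\kappa+\kappa_1)+O(|\sigma|k_\e),\\
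\p_sJ&=\chi\Lambda\big((p-1)\tau\kappa_1+O(\phi^{1/2})\kappa\big)+O(|\sigma|k_\e).
\end{aligned}
\end{equation}

\begin{lemma}\label{main}
Let $0\le j\le N$. Let $\rho(s)>0$ be such that $\gamma=\rho_s/\rho$ and $\gamma_s$ are bounded, and let $v,v_s,v_{ss}\in L^2(\rho\,ds)$. Then
\begin{equation}\label{identity}
\int\frac\rho\phi\,v\,\mathcal L_jv\,ds=\frac14\iint\frac\rho\phi\,\chi\Lambda S\,\Delta^2\,d\sigma\,ds+O(\lambda)\int\rho v^2ds,
\end{equation}
where
$$
S=-\big(\gamma-(2p+1-2j)\tau\big)(\kappa+\kappa_1)+(2j+1)p\,\tau\kappa_1+S_0,\qquad |S_0|\le K\phi^{1/2}\kappa .
$$
The constant $K$ depends only on $p$ and on bounds for $f$, $1/f$, $\|\p_sf\|$ and $\|\p_s^4f\|$. In particular $S\le0$ for the weight
\begin{equation}\label{rho}
\rho=\xi^a(1-\xi)^b\exp\Big(K\int_{-\infty}^s\phi^{1/2}\Big),
\end{equation}
provided that
\begin{equation}\label{ab}
a\ge2p+1-2j+\tfrac23(2j+1)p,\qquad b\le2p+1-2j .
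\end{equation}
\end{lemma}

\begin{proof}
By density we may take $v\in C_c^\infty$. We use $\simeq$ for equality up to $O(\lambda)\int\rho v^2$. By \eqref{k}, this covers every term bounded by $C\iint\rho\,\phi^{-1}|\sigma|k_\e(v^2+v'^2)$.

Let $\hat J=\phi^{2p+1}J$ and $\eta=\rho\,\phi^{-2p-2}$. Both $\hat J$ and $\p_s\hat J=\phi^{2p+1}(\p_sJ+(2p+1)\tau J)$ are symmetric in $(s,s')$. For a symmetric kernel $H$ and a function $c(s)$,
$$
\iint c\,v\,H\Delta=\frac12\iint cH\Delta^2+\frac12\iint(c-c')Hv'\Delta .
$$
Therefore, if $c$ is bounded and Lipschitz, and $H$ is $J$ or $\p_sJ$,
\begin{equation}\label{sym}
\iint\frac\rho\phi\,c\,v\,H\Delta\simeq\frac12\iint\frac\rho\phi\,c\,H\Delta^2 .
\end{equation}
An integration by parts gives
$$
\int\frac\rho\phi\,v\,\p_s\!\int J\Delta=-\iint\eta\,v_s\hat J\Delta-\iint\frac\rho\phi(\gamma-\tau)\,vJ\Delta .
$$
In the first term we symmetrize in $(s,s')$. The factor $\Delta\,(\eta v_s-\eta'v_s')$ is half the derivative of $\Delta^2$ along the vector field $(\eta,\eta')$ in the $(s,s')$-plane. We integrate by parts, noting that $\hat J\Delta^2$ vanishes on the diagonal, and return to the variables $(s,\sigma)$. The result is
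$$
-\iint\eta\,v_s\hat J\Delta=\frac14\iint\Delta^2\Big[(\eta_s+\eta_s')\hat J+\eta\,\p_s\hat J+(\eta-\eta')\,\p_\sigma\hat J\Big].
$$
Since $\eta_s/\eta=\gamma-(2p+2)\tau$, the bracket equals
$$
\frac\rho\phi\Big[\big(\gamma-(2p+2)\tau\big)(2J+\sigma\p_\sigma J)+\p_sJ+(2p+1)\tau J+O(|\sigma|k_\e)\Big].
$$
By \eqref{sym}, the remaining terms add $\frac\rho\phi[-2(\gamma-\tau)J+2(p-j)\tau J+2j\p_sJ]$ to it. Altogether,
$$
\int\frac\rho\phi\,v\,\mathcal L_jv\simeq\frac14\iint\frac\rho\phi\,\Delta^2\Big[\big(\gamma-(2p+2)\tau\big)\sigma\p_\sigma J+(2j+1)(\p_sJ-\tau J)\Big].
$$
Now \eqref{Jder} gives \eqref{identity}. The term $S_0$ comes only from the $O(\phi^{1/2})$ in \eqref{Jder}, which accounts for the dependence of $K$.

For the weight \eqref{rho} we have $\gamma=a(1-\xi)-b\xi+K\phi^{1/2}$. Also $\tau=(1-\xi)-\xi$, and \eqref{kappa} gives $\tau\kappa_1\le\frac23(1-\xi)(\kappa+\kappa_1)$. Hence
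$$
\frac{-S}{\kappa+\kappa_1}\ge(1-\xi)\Big(a-(2p+1-2j)-\tfrac23(2j+1)p\Big)+\xi\,(2p+1-2j-b)\ge0. \qedhere
$$
\end{proof}

The exponential factor in \eqref{rho} lies between $1$ and $e^{\pi K}$.

\subsection{Evolution of $\|f\|_X$ and existence}
For $0<\nu\le\lambda$ we couple \eqref{tips} with
\begin{equation}\label{reg}
f_t+\nu\p_s^4f=\mathcal F .
\end{equation}
For $\nu t\le1$, the $k$-th derivative of the kernel of $e^{-\nu t\p_s^4}$ has norm $O((\nu t)^{-k/4})$ in $L^1(e^{C|s|}ds)$, for any fixed $C$. So this semigroup is bounded on $X$, and it maps $Y$ to $X$ with norm $O((\nu t)^{-1/2})$.

By Lemmas \ref{lemfar} and \ref{lemnear}, Duhamel's formula gives a local solution in $C_tX$. It can be continued while its size is bounded and the gaps stay away from zero. By \eqref{Y} and the linear parabolic energy estimate, each of $\p_sf$, $\p_s^4f$ and $\p_s^Nf$ has two more derivatives in $L^2_t$ of its weighted space. This justifies the computations below. For all our weights, $-\nu\int\rho\,v\,\p_s^4v\le C\nu\int\rho v^2$ and $|\int\rho Avv_s|\le C\lambda\int\rho v^2$.

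Let the datum have size $R$. Fix the constant $K$ of Lemma \ref{main} that corresponds to the bounds
\begin{equation}\label{boot1}
f,\quad 1/f,\quad \|\p_sf\|,\quad \|\p_s^4f\|,\quad L,\quad 1/L\ \le\ 2R .
\end{equation}
Let $\rho$ be the weight \eqref{rho} with $a=32(p-2)-1$ and $b=-1$. It is $\mu_N^2/\phi$ times the exponential factor. For $j=N=20$, condition \eqref{ab} reads $\frac83p\ge26$ and $p\ge19$, so it holds. We work on a time interval on which \eqref{boot1} and
\begin{equation}\label{boot2}
\int\rho\,(\p_s^Nf)^2ds\le2e^{\pi K}R^2
\end{equation}
hold for every patch. There the size is at most some $R'$ determined by $R$, and the constants below depend on $R'$.

At top order, \eqref{eqv} and Lemma \ref{main} give
$$
\frac d{dt}\int\rho\,(\p_s^Nf)^2ds\le C\lambda .
$$
For $j=4$ we use \eqref{identity} with the weight $1/\phi$. Now $S$ has no sign, but $|S|\le Ck_\e$, and
$$
\int\sigma^2k_\e\,d\sigma=\e^2\log(1+\e^{-2})\le C\lambda\phi^{2p-3}\le C\lambda\phi\mu^2 .
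$$
Writing $\Delta=\sigma Dv$, we conclude from \eqref{interp} that
$$
\frac d{dt}\|\p_s^4f\|^2\le C\lambda+C\lambda\|\mu\,\p_s^5f\|^2\le C\lambda .
$$
So the derivative lost at this level is paid for by the decay of $\e$. Finally, \eqref{Y}, \eqref{Wbound} and Duhamel's formula give
$$
\frac d{dt}\|\p_sf\|^2+|\dot L|\le C\lambda,\qquad \|f(t)-f(0)\|_{L^\infty}\le C\big(\lambda t+(\nu t)^{1/4}\big).
$$
If $T_0$ is small, these inequalities improve \eqref{boot1} and \eqref{boot2} for $t\le T_0/\lambda$. Hence the solution of \eqref{reg} has size $R'$ until time $T_0/\lambda$, or until a gap closes.

The tips are uniformly Lipschitz in time, and $\p_tf$ is bounded in $L^2_{\rm loc}$. Along a sequence $\nu\to0$, the existence times and the tips converge, and the functions $f_i$ converge in $C_tC^2_{\rm loc}$. Since $|f_s|\le C\phi^{1/2}$, they also converge uniformly in $s$. The limit solves \eqref{tips} and \eqref{eqf}, has size $R'$, and satisfies $|f_t|\le C\lambda$. It is defined until time $T_0/\lambda$ or until one of its gaps first closes. This proves existence.

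\subsection{Uniqueness}
Every admissible solution satisfies \eqref{tips}. Indeed, if the numerator of $W$ had a nonzero value $c$ at an endpoint, then \eqref{eqf} would contain the unbounded term $c\,\phi^{-1}(f_s+p\tau f)$, while all the other terms are bounded.

Take two admissible solutions with the same datum, and let $v_i=f_i-\tilde f_i$. For a patch with $\theta_i>0$, let $\rho_i$ be the weight \eqref{rho} with $a=3p$, $b=1$, and $K$ valid for all convex combinations of $f_i$ and $\tilde f_i$. For $\theta_i<0$ use its reflection. Condition \eqref{ab} holds with $j=0$. Set
$$
\mathcal D^2=\sum_i\Big(|l_i-\tilde l_i|^2+|r_i-\tilde r_i|^2+\int\rho_iv_i^2\,ds\Big).
$$
Since $\int\phi^{4p-6}\rho_i^{-1}ds<\infty$, the quantity \eqref{Wdiff} is at most $C\mathcal D$.

Write $\mathcal N[f]-\mathcal N[\tilde f]$ as the integral of the linearization of $\mathcal N$ along $\tilde f+\vartheta v$. That linearization is $-\int J\Delta\,d\sigma+v\int\p_fm\,d\sigma$. Subtracting the two equations \eqref{eqf}, we get
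$$
Lv_t=\frac\theta\phi\int_0^1\mathcal L_0^{\vartheta}v\,d\vartheta-\tilde Av_s+O(|v|+\mathcal D),\qquad |\tilde A|+|\tilde A_s|\le C,
$$
where $\mathcal L_0^\vartheta$ is the operator $\mathcal L_0$ built from $\tilde f+\vartheta v$. Lemma \ref{main} applies to each $\mathcal L_0^\vartheta$, and $\rho_i$ is integrable. Hence $\frac d{dt}\mathcal D^2\le C\mathcal D^2$, and $\mathcal D=0$. Theorem \ref{LE} is proved. \qed

\section{Proof of Theorems \ref{collision} and \ref{odd} and Proposition \ref{nocontact}}\label{s4}

\subsection{Proof of Theorem \ref{collision}}
Let $g=l_2-r_1$. For $x\in[r_1,l_2]$ we have $w_k(x')\le C\lambda\min(1,|x-x'|)^p$. Therefore \eqref{U} gives
$$
|\p_xU(x)|\le C\sum_k\int\frac{w_k(x')^2}{|x-x'|^4}\,dx'\le C\lambda^2 .
$$
By \eqref{tips}, $|\dot g+c|\le C\lambda^2g$ on the interval of Theorem \ref{LE}. Choose $\delta$ with $C\delta\le c/2$ and $2\delta<cT_0$. Then $g$ decreases and $\dot g\le-c/2$, so the gap closes at a time $T\le2g_0/c<T_0/\lambda$. The formula for $T$ and the limit of $\dot g$ follow from the same inequality. \qed

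\subsection{A lower bound for the speed of an edge}

\begin{lemma}\label{speed}
Let $w$ be an edge profile at $r$ that solves \eqref{contour}. Suppose that $\Psi\ge cw$ for $|x-r(t)|<\delta'$, where $c>0$ and $0<\delta'\le\delta$. Then $r(t)\ge r(0)+ct$.
\end{lemma}

\begin{proof}
Both $w$ and $\Psi$ vanish for $x\ge r(t)$. So $\mathcal M(x,t)=\int_x^{r(t)+\delta}w\,dx'$ is $C^1$, with $\mathcal M_x=-w$ and $\mathcal M_t=\Psi$. Thus $\mathcal M_t+c\mathcal M_x\ge0$ for $|x-r(t)|<\delta'$.

Fix $t_0$. For $t>t_0$ close to $t_0$, and all $x_0<r(t_0)$ close to $r(t_0)$, we obtain
$$
\mathcal M(x_0+c(t-t_0),t)\ge \mathcal M(x_0,t_0)>0 .
$$
Hence $r(t)\ge r(t_0)+c(t-t_0)$. Since $r$ is continuous, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{odd}}
For $x<0$, oddness gives
\begin{equation}\label{oddker}
\psi(x,y)=\int_{\{x'<0\}}\big[G(x-x',y,y')-G(x+x',y,y')\big]\theta(x',y')\,dx'dy' .
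\end{equation}
The kernel $G(z,y,y')$ is strictly decreasing in $|z|$, so the integrand is nonnegative. We may therefore bound $\psi$ from below by restricting the integral.

(a) Fix $Z>0$ and $0<\eta<1$. The function $\p_xw$ is uniformly continuous and vanishes at the tip. So if $x<r(t)$ is close enough to $r(t)$, uniformly in $t$, then $w(x')\ge(1-\eta)w(x)$ for $|x'-x|\le Zw(x)$. For these $x'$ we also have $|x+x'|/w(x)\to\infty$ uniformly as $x\to r(t)$. Restricting \eqref{oddker} and rescaling, we find
$$
\frac{\Psi(x)}{w(x)}\ge\int_{-Z}^Z\int_0^{1-\eta}G(z,1,y)\,dy\,dz-o(1).
$$
By \eqref{cstar}, the double integral tends to $c_*$ as $Z\to\infty$ and $\eta\to0$. Hence Lemma \ref{speed} applies with every $c<c_*$.

(b) Suppose that $|\p_xw|\le B$ on $[0,T]$, with $B\ge1$. Then $w(x)\le B|x|$. For $|x'-x|\le w(x)/(2B)$ we have $x'<0$, $w(x')\ge w(x)/2$ and $|x+x'|\ge3w(x)/(2B)$. So \eqref{oddker} gives $\Psi\ge cw$ for $x<0$, where
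$$
c=\int_{|z|<1/(2B)}\int_0^{1/2}\Big[G(z,1,y)-G\big(\tfrac3{2B},1,y\big)\Big]dy\,dz>0 .
$$
As $\Psi(0,t)=0$, the function $\mathcal M=\int_x^0w\,dx'$ satisfies $\mathcal M_t+c\mathcal M_x\ge0$. For small $t>0$ we conclude that $0=\mathcal M(0,t)\ge \mathcal M(-ct,0)>0$, a contradiction. \qed

\subsection{Proof of Proposition \ref{nocontact}}
Suppose such a solution exists, and let $B\ge1$ bound $|\p_xw|$. Let $x<r(t)$ be close to $r(t)$, so that $a=w(x,t)$ is small. Then $\theta=1$ on the truncated cone
$$
\{2a<y'<\delta,\ |x'-x|<y'/(2B)\},
$$
and on this cone $G(x-x',a,y')\ge c\,a/y'^2$. The rest of $Q(t)$ makes a nonnegative contribution to $\psi(x,a)$, and the exterior of $Q(t)$ contributes $O(a)$. Hence $\Psi\ge(c\log(1/w)-C)\,w$ near the edge, uniformly in $t$. Lemma \ref{speed} then applies with an arbitrarily large speed, which is impossible. \qed

\section{Proof of Theorem \ref{single}}\label{s5}

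We show that the centroid of the patch is slower than its rear tip.

By \eqref{contour}, $M$ is conserved. So is $I$, because $\dot I=2\int w_x\Psi\,dx=-2\int\theta\,\p_x\psi$. This vanishes since the operator $\theta\mapsto\psi$ is symmetric and commutes with translations in $x$.

Let $A_z(a)=\arsinh(a/|z|)$, so that $F(z,a,b)=2A_z(a)-A_z(a-b)-A_z(a+b)$. Write $w'=w(x')$ and $z=x-x'$. By \eqref{cstar},
$$
\int(\Psi-c_*w)\,dx=\iint\big[A_z(2w)-A_z(w-w')-A_z(w+w')\big]dx\,dx' .
$$
This integral converges absolutely. Indeed, the integrand equals $F(z,w,w')-F(z,w,w)$, which vanishes when $w=0$, is $O(|z|^{-3})$ at infinity, and has at most a logarithmic singularity at $z=0$. We symmetrize in $(x,x')$. Since $A_z$ is odd, and concave on $[0,\infty)$,
$$
\int(\Psi-c_*w)\,dx=\iint\Big[\frac{A_z(2w)+A_z(2w')}2-A_z(w+w')\Big]dx\,dx'\le0 .
$$
Thus the centroid $\bar x=M^{-1}\int xw\,dx$ has speed $M^{-1}\int\Psi\,dx\le c_*$. By \eqref{tips},
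\begin{equation}\label{virial}
\frac d{dt}(\bar x-l)\le-U(l)\le0 .
\end{equation}

In particular $\bar x-l\le\ell$ at all times. By Markov's inequality, the interval $\Omega=(l,l+2\ell)$ carries at least half of the mass. The integrand in \eqref{U} decreases with $|x-x'|$. Using this and the Cauchy--Schwarz inequality, we get
\begin{align*}
U(l)&\ge2\int_\Omega\Big(\frac1{2\ell}-\frac1{\sqrt{4\ell^2+w^2}}\Big)dx\ge\frac1{2\ell}\int_\Omega\frac{w^2}{4\ell^2+w^2}\,dx\\
&\ge\frac1{2\ell}\,\frac{\big(\int_\Omega w\,dx\big)^2}{\int_\Omega(4\ell^2+w^2)\,dx}\ge\frac{M^2}{8\ell\,(8\ell^3+I)} .
\end{align*}
The quantity $\bar x-l$ starts at $\ell$ and must remain positive. So \eqref{virial} gives the bound on $T_*$.

Finally, suppose that $\|f\|_X$ and $\|1/f\|_{L^\infty}$ stayed bounded up to $T_*$. The identity $M=\lambda L^2\int_0^1\phi^pf\,d\xi$ would then bound $L$ and $1/L$, and Theorem \ref{LE} would extend the solution beyond $T_*$. \qed

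\end{document}
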